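\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\renewcommand{\subset}{\subseteq}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\St}{St}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
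\newcommand{\red}{\mathrm{red}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\begin{document}

\title[Von Neumann algebras of right-angled Artin groups]{Classification of the von Neumann algebras of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the group von Neumann algebras of all finitely generated right-angled Artin groups. Two such factors are isomorphic, or isomorphic after a prescribed amplification, if and only if their graphs are related by three explicit moves. The proof combines the relative bi-exactness of graph products with the recently announced isomorphism of the free group factors. As applications, we show that the isomorphism problem for these algebras is decidable, that their fundamental groups are trivial or all of $\mathbb{R}_{>0}$, and that the factor of a tree remembers exactly the tree without its leaves.
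\end{abstract}

\maketitle

\section{Introduction and main results}

Deciding when two groups have the same von Neumann algebra is one of the oldest problems of the subject. All amenable i.c.c.\@ groups give the same factor \cite{con}, while deformation/rigidity theory and bi-exactness have produced many groups with the opposite behaviour. Both behaviours occur among the \emph{right-angled Artin groups}
\[
A_\Gamma=\langle v\in\Gamma\mid [v,w]=1\text{ if $v$ and $w$ are adjacent}\rangle ,
\]
where $\Gamma$ is a finite simple graph. The group $A_\Gamma$ determines $\Gamma$, but the algebra $\rL(A_\Gamma)$ does not.

Rigidity theorems for graph product von Neumann algebras were obtained in \cite{cdd,bcc,dv,cc,hi}. The best result for right-angled Artin groups is due to Horbez and Ioana \cite{hi}. They distinguish the algebras $\rL(A_\Gamma)$ for transvection-free graphs, cover a few further cases, and leave the general classification open. That problem contains the free group factor problem, whose solution $\rL(\mathbb F_2)\cong\rL(\mathbb F_3)$ was recently given in the preprint \cite{oai}. On the side of rigidity, Hoshino \cite{hos} proved that graph products of bi-exact groups are bi-exact relative to their link subgroups, with no hypothesis on the graph. In this article we use these two theorems to solve the classification problem for all finite graphs.

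We need some terminology. We write $\Lk v$ for the set of neighbours of $v$, and put $\St v=\Lk v\cup\{v\}$ and $\Lk T=\bigcap_{v\in T}\Lk v$, with $\Lk\emptyset=\Gamma$. For $C\subset\Gamma$, let $\partial C$ be the set of vertices outside $C$ with a neighbour in $C$, and let $\ov C=C\cup\partial C$. A vertex $v$ is \emph{dominated} if $\Lk v\subset\Lk w$ for some $w\neq v$. We put $D(u)=\{v\mid\St v\subset\St u\}$.

A \emph{weighted graph} is a finite simple graph in which each vertex is declared \emph{abelian} or \emph{free}, and each abelian vertex $v$ has a \emph{mass} $m(v)>0$. A graph $\Gamma$ gives a weighted graph $\Gamma^{\red}$ as follows. First identify vertices with the same star. Then declare the dominated vertices free, and the others abelian of mass $1$. Finally identify free vertices with the same link.

A set $T$ of vertices is \emph{tied} if $\Lk T=\emptyset$, or if there is a nonempty connected set $C$ with $T\subset\ov C$ and $\Lk T\cap\ov C=\emptyset$. A function $\lambda:\Gamma\to\mathbb R$ is \emph{balanced} if, for every $T$, it has the same sum $\mu(T)$ on all maximal cliques of $\Lk T$, and $\mu(T)=0$ when $T$ is tied. This is a finite system of linear equations. We write $|\lambda|=\mu(\emptyset)$.

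We consider the following \emph{moves} on weighted graphs, and their inverses.
\begin{enumerate}[label=(\Roman*)]
\item Suppose that two non-adjacent vertices $a,b$ are separated by $L=\Lk a\cap\Lk b$, and that no vertex has link $L$. Add a free vertex with link $L$.
\item Suppose that $u$ is abelian and that some vertex outside $\St u$ is adjacent to all of $L=\partial D(u)$. Replace $D(u)$ by two copies, each attached to $L$ as before, with no edges between them. Divide the mass of $u$ between its two copies, and copy the other masses.
\item For a balanced $\lambda$, replace every mass $m(v)$ by $e^{-\lambda(v)}m(v)$.
\end{enumerate}
The \emph{scale} of move (III) is $e^{|\lambda|}$, and the other moves have scale $1$. The pairs in move (I) are the \emph{two-pairs} of graph theory \cite{hhm}.

\begin{mainthm}\label{thmA}
Let $\Gamma$ and $\Lambda$ be nonempty finite simple graphs in which no vertex is adjacent to all the others, and let $t>0$. Then $\rL(A_\Gamma)^t\cong\rL(A_\Lambda)$ if and only if $\Gamma^{\red}$ can be transformed into $\Lambda^{\red}$ by finitely many moves whose scales have product $t$.
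\end{mainthm}

The hypothesis only says that the algebras are $\mathrm{II}_1$ factors. Vertices adjacent to all the others contribute a tensor factor $\rL(\mathbb Z)$, so Theorem \ref{thmA} classifies all the algebras $\rL(A_\Gamma)$. Although the moves involve real parameters, the classification is effective.

\begin{mainthm}\label{thmB}
There is an algorithm which decides, given finite graphs $\Gamma$ and $\Lambda$, whether $\rL(A_\Gamma)\cong\rL(A_\Lambda)$. For factors, stable isomorphism is also decidable, and the fundamental group of $\rL(A_\Gamma)$ is either $\{1\}$ or $\mathbb R_{>0}$.
\end{mainthm}

For a tree $\Gamma$, let $\Gamma^\circ$ be the tree obtained by removing its leaves.

\begin{maincor}\label{corC}
Let $\Gamma$ and $\Lambda$ be finite trees of diameter at least $3$. Then $\rL(A_\Gamma)\cong\rL(A_\Lambda)$ if and only if $\Gamma^\circ\cong\Lambda^\circ$. These factors have trivial fundamental group. They are stably isomorphic if and only if $\Gamma^\circ\cong\Lambda^\circ$ or both diameters are at most $4$.
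\end{maincor}

In contrast, all these groups are quasi-isometric \cite{bn}. For graph products of the hyperfinite $\mathrm{II}_1$ factor, Caspers and Chen \cite{cc} showed that $\Gamma^\circ$ is an invariant. Horbez and Ioana \cite{hi} leave open whether $\rL(A_\Gamma)$ distinguishes graphs without collapsible complete or edgeless subgraphs. Corollary \ref{corC} shows that it does not: take the path on five vertices, with and without an extra leaf at its middle vertex.

In the next result there is no rigidity hypothesis on the second graph.

\begin{maincor}\label{corD}
Let $\Gamma,\Lambda$ be as in Theorem \ref{thmA}. Suppose that $\Gamma$ has no two-pair and no two vertices with the same star. Then $\rL(A_\Gamma)^t\cong\rL(A_\Lambda)$ if and only if $t=1$ and $\Lambda$ is obtained from $\Gamma$ by replacing each vertex with a nonempty clique.
\end{maincor}

\begin{remark}
(1) The theorem of \cite{oai} is used as a black box, in both directions of Theorem \ref{thmA}. All four results above depend on it.

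(2) Dykema and R\u adulescu \cite{dr} showed that an isomorphism of the free group factors implies $P*Q\cong P*Q*\rL(\mathbb Z)$ for $\mathrm{II}_1$ factors $P,Q$. Move (I) is an amalgamated form of this. In particular, the invariance of the number of all connected components, as stated in \cite[Theorem 1.1]{dhkt}, is incompatible with \cite{oai}, independently of our results.
\end{remark}

The proof goes as follows. In Section 3 we use relative bi-exactness to show that an isomorphism matches a lattice of parabolic subalgebras. These have centres, and one of them can be distributed over several subalgebras on the other side. In Section 4 we cut an isomorphism into pieces and reassemble it after changing the graph near a vertex. Section 5 treats graphs with only free vertices, where the balanced functions describe exactly how the vertex factors can be amplified. In Section 6 we remove the abelian vertices by induction.

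\section{Preliminaries}

All von Neumann algebras are finite with separable predual. We write $\sA=\rL(\mathbb Z)$ and $\sF=\rL(\mathbb F_2)$. A set of vertices is identified with the full subgraph it spans.

\subsection{Weighted graphs}

For the induction we allow some free vertices to be \emph{marked}, which means that they have a colour and a mass. Move (I) adds or removes only unmarked vertices, move (II) copies marks, and move (III) changes all masses. A weighted graph is \emph{reduced} if no abelian or marked vertex is dominated, no two abelian vertices have the same star, and no two free vertices have the same link. For example, $\Gamma^{\red}$ is reduced. A graph is \emph{saturated} if move (I) cannot add a vertex.

Let $G_S$ be the graph product over $S\subset\Gamma$ with $\mathbb Z$ at abelian vertices and $\mathbb F_2$ at free vertices, and let $M_S=\rL(G_S)$. Put $v^\perp=\St v$ if $v$ is abelian and $v^\perp=\Lk v$ if $v$ is free. We write
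\[
S^\perp=\bigcap_{v\in S}v^\perp,\qquad \wh S=S\cup\Lk S,\qquad Z(S)=\wh S^\perp .
\]
Then $M_S'\cap M_\Gamma=M_{S^\perp}$, and the centre of $M_{\wh S}=M_S\ot M_{\Lk S}$ is $M_{Z(S)}$. Sets of the form $T^\perp$ are called \emph{closed}. A closed set satisfies $S=S^{\perp\perp}$ and $Z(S)=S\cap S^\perp$. Its \emph{height} is the greatest length of a chain of closed subsets of it. An abelian vertex $u$ is \emph{top} if $u^{\perp\perp}=\{u\}$.

\begin{lemma}\label{reduced}
Moves preserve reducedness. Every reduced graph becomes saturated after finitely many moves (I).
\end{lemma}
\begin{proof}
In moves (I) and (II), we have $L=\Lk a\cap\Lk b$ for two non-adjacent vertices of the smaller graph. So $v\in L$ and $\Lk v\subset\St w$ imply $w\in L$. Hence the move does not change the relation $\Lk v\subset\St w$ within a copy of the smaller graph. A vertex dominated by the new vertex of (I) is dominated by $a$ or $b$. In (II) the relation never holds between the two copies of $D(u)$, because $D(u)\ne\{u\}$ when $u$ is undominated. This proves the first assertion.

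The new vertex $x$ of (I) has $x^\perp=a^\perp\cap b^\perp$, so the number of closed sets does not change. This number bounds the number of free vertices.
\end{proof}

\subsection{Equivalences}

An \emph{equivalence} between $M$ and $N$ is a corner $X=1_M\cM1_N$ of a finite von Neumann algebra $\cM$, the \emph{linking algebra}. Here $1_M,1_N$ are complementary projections of central support one, whose corners are $M$ and $N$. An equivalence induces an isomorphism of centres. Equivalences can be inverted, composed and tensored. We write compositions from left to right.

An equivalence $X=(X_{ij})$ between finite direct sums $\bigoplus M_i$ and $\bigoplus N_j$ of tracial algebras has \emph{scale} $t$ if $\cM$ has a trace restricting to $\tau$ on every $M_i$ and to $t\tau$ on every $N_j$. For $\mathrm{II}_1$ factors, such an equivalence exists exactly when $M^t\cong N$. We use the same term for central summands, without renormalizing $\tau$. We say that $X$ \emph{contains} an equivalence $X_0$ between subalgebras if there is a bimodule map $X_0\to X$ preserving the products $\xi\eta^*$ and $\xi^*\eta$.

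\begin{theorem}[\cite{oai}, with \cite{dy2,rad}]\label{fgf}
All interpolated free group factors are isomorphic to $\sF$, and $\sF^t\cong\sF$ for all $t>0$.
\end{theorem}

\begin{lemma}\label{tree}
Let $M$ and $N$ be the amalgamated free products of two finite trees of tracial algebras, with vertices coloured alternately black and white. Suppose we have equivalences of scale $t$ between the direct sums of the black vertex algebras, of the white vertex algebras, and of the edge algebras. Suppose that $X_{ij}$ contains $X_{ef}$ whenever $i,j$ are endpoints of the same colour of the edges $e,f$. Then some equivalence of scale $t$ between $M$ and $N$ contains every $X_{ij}$.
\end{lemma}
\begin{proof}
Amplify the black and the white linking algebras by repeating the unit of each vertex algebra once for every incident edge. Both then contain the linking algebra $\cM_0$ of the edges, unitally and with the same trace. Form their free product over $\cM_0$. Compression by a projection of central support one in $\cM_0$ commutes with this free product. Since the graphs are trees, the two corners are therefore $\Mat_k(M)$ and $\Mat_l(N)$, where $k,l$ are the numbers of edges. Compress to one edge on each side.
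\end{proof}

\begin{lemma}\label{freeprod}
Let $(X_{ij})$ be an equivalence of scale $t$ between $\bigoplus_{i=1}^kP_i$ and $\bigoplus_{j=1}^lQ_j$, with all summands diffuse. Let $P$ be the free product of the $P_i$ and finitely many copies of $\sA$ or $\sF$, with at least two free factors in all. Form $Q$ similarly from the $Q_j$. Then some equivalence of scale $t$ between $P$ and $Q$ contains every $X_{ij}$.
\end{lemma}
\begin{proof}
Put $e=\sum1_{P_i}$ and $f=\sum1_{Q_j}$. We first find an atomic subalgebra $\mathcal D$ of the linking algebra which contains all these units and in which $e,f$ have central support one. After cutting by countably many central projections, we may assume that $k=l=1$ and, up to symmetry, that $n[e]\le[f]\le(n+1)[e]$ with $n\ge1$. Then $e=e_1+e_2$, where $f$ is a sum of $n$ copies of $e_1$ and $n+1$ copies of $e_2$. This gives a suitable sum of two matrix algebras. By diffuseness we can enlarge $\mathcal D$ so that its minimal projections have trace less than $\min(1,t)/2$.

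Let $P^0\subset P$ be the free product of the algebras $\mathcal D\cap P_i$ and the extra free factors, and define $Q^0$ likewise. They are interpolated free group factors by \cite{dy1}. By Theorem \ref{fgf} there is an equivalence of scale $t$ between them. The linking algebra of $\Mat_k(P^0)$ and $\Mat_l(Q^0)$ is a $\mathrm{II}_1$ factor, so it contains a trace-preserving copy of $\mathcal D$. Such embeddings of an atomic algebra are unique up to unitary conjugacy, so we may put the $\mathcal D\cap P_i$ and $\mathcal D\cap Q_j$ in their standard diagonal positions. Now apply Lemma \ref{tree} to the stars with centres $P^0,Q^0$ and leaves $P_i,Q_j$.
\end{proof}

By measurable selection, Lemma \ref{freeprod} also holds for measurable fields of equivalences.

\subsection{Intertwining and relative bi-exactness}

We use Popa's intertwining technique \cite{pop}, and relative amenability in the sense of \cite{op2}. Non-unital target algebras are unitized. Recall that $M_S\prec M_T$ implies $S\subset T$.

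By \cite[Theorem A]{hos}, $G_T$ is bi-exact relative to the subgroups $G_{T\cap\Lk v}$, $v\in T$. Together with \cite[Theorem 15.1.5]{bo}, this gives the following.

\begin{theorem}\label{solid}
If $Q\subset f\Mat_n(M_T)f$ satisfies $Q\nprec M_{T_0}$ for all $T_0\subsetneq T$, then its relative commutant in $f\Mat_n(M_T)f$ is amenable.
\end{theorem}

Let $\cM$ be the linking algebra of an equivalence between $M=M_\Gamma$ and $N=M_\Lambda$. For $T\subset\Lambda$ we write $N_T$ instead of $M_T$. For $Q\subset r\cM r$, let $\cR(Q,T)$ be the weakly closed span of the elements $\xi\in r\cM1_N$ such that $Q\xi$ lies in a finitely generated right $N_T$-module. It is nonzero exactly when $Q\prec N_T$. All definitions and statements below are also used with the two graphs exchanged.

The first part of the next lemma is a form of the control of quasi-normalizers used in \cite{bcc,hi}.

\begin{lemma}\label{support}
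Suppose that $Q\nprec N_{T_0}$ for all $T_0\subsetneq T$.
\begin{enumerate}
\item The space $\cR(Q,T)^*\cR(Q,T_1)$ is zero unless $T\subset T_1$, and it lies in the $L^2$-closed span of $N_{\Lk T}N_{T_1}$. The right support $q$ of $\cR(Q,T)$ is central in $N_{\wh T}$.
\item If $\cR(Q,T)$ has left support $r$, then $Q'\cap r\cM r$ is amenable relative to $N_{\Lk T}q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $\cR(Q,T)$ is generated by the entries of partial isometries $\xi$ with $a\xi=\xi\theta(a)$, where $\theta:Q\to\Mat_n(N_T)$ is a homomorphism and $\theta(1)$ is the support of $E_{\Mat_n(N_T)}(\xi^*\xi)$. For these, $\theta(Q)\nprec_{\Mat_n(N_T)}N_{T_0}$ whenever $T_0\subsetneq T$.

Let $\eta\in\cR(Q,T_1)$. If $\xi^*\eta$ has a nonzero component on the double coset $G_TgG_{T_1}$, then $\theta(Q)\prec\rL(G_T\cap gG_{T_1}g^{-1})$ inside $\Mat_n(N_T)$. By \cite[Section 3]{am}, this intersection is conjugate in $G_T$ to some $G_{T_0}$ with $T_0\subset T\cap T_1$, and the normalizer of $G_T$ is $G_{\wh T}$. Hence $T_0=T\subset T_1$ and $g\in G_{\Lk T}G_{T_1}$. Since $\cR(Q,T)$ is a right $N_{\wh T}$-module, (1) follows.

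By (1), $\xi^*(Q'\cap r\cM r)\xi$ lies in $B\ot N_{\Lk T}$, where $B$ is the relative commutant of $\theta(Q)$ in $\theta(1)\Mat_n(N_T)\theta(1)$. The algebra $B$ is amenable by Theorem \ref{solid}. Since $\xi=\xi q$ and the projections $\xi\xi^*$ have supremum $r$, we get (2).
\end{proof}

\section{Rigidity of parabolic subalgebras}

Let $X$ be an equivalence between $M_\Gamma$ and $N_\Lambda$. For $S\subset\Gamma$ and $T\subset\Lambda$, let $X(S,T)$ be the part of $X$ lying in the closed span of the $M_S$-$N_T$-subbimodules of $L^2X$ that are finitely generated on both sides. Let $p_{S,T}$ and $q_{S,T}$ be its left and right supports. We call $T$ a \emph{partner} of $S$ if $X(S,T)\neq0$. We call $S$ \emph{visible} if $\bigvee_Tp_{S,T}=1$.

Let $Y$ be an equivalence between central summands $M_Sp$ and $N_Tq$. The \emph{$Y$-isotypic part} of $X$ is spanned by the subbimodules which embed in $L^2Y$. We say that $X$ \emph{carries} $Y$ if this part has left support $p$ and right support $q$.

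\subsection{Partners}

The lemmas of this subsection apply equally to equivalences between central summands of $M_\Gamma$ and $N_\Lambda$.

\begin{lemma}\label{structure}
Let $T$ be a partner of $S$.
\begin{enumerate}
\item $X(S,T)$ is an equivalence between the central summands $M_{\wh S}p_{S,T}$ and $N_{\wh T}q_{S,T}$. For fixed $S$ the projections $p_{S,T}$ are mutually orthogonal.
\item Almost every fibre of $X(S,T)$ over the centre is the tensor product of an equivalence between the factors $M_{S\sm Z(S)}$, $N_{T\sm Z(T)}$ and an equivalence between the factors $M_{S^\perp\sm Z(S)}$, $N_{T^\perp\sm Z(T)}$. In particular $X(S,T)\subset X(S^\perp,T^\perp)$.
\item If $S$ is closed, then $T$ is closed, $X(S,T)=X(S^\perp,T^\perp)$, and $X$ carries an equivalence $Y_{S,T}$ between $M_Sp_{S,T}$ and $N_Tq_{S,T}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The space $X(S,T)$ is an $M_{\wh S}$-$N_{\wh T}$-bimodule, and its two inner products take values in these algebras by Lemma \ref{support}. If $X(S,T)^*X(S,T_1)\ne0$, then $N_T$ and $N_{T_1}$ intertwine into each other, so $T=T_1$.

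(2) A fibre is a stable isomorphism between tensor products of factors $B_1\ot B_2$ and $C_1\ot C_2$ under which $B_1\prec C_1$ and $C_1\prec B_1$. By \cite[Proposition 12]{op1}, we may conjugate $B_1$ into an amplification $C_1^s$. Then $C_1^s=B_1\ot(B_1'\cap C_1^s)$, and the last factor is finite-dimensional because $C_1\prec B_1$. So the fibre splits. The cases where one of the factors is $\mathbb C$ are immediate. The second tensor factors integrate to an equivalence between $M_{S^\perp}p_{S,T}$ and $N_{T^\perp}q_{S,T}$, for which $X(S,T)$ is isotypic.

(3) Applying (2) twice gives $X(S,T)\subset X(S,T^{\perp\perp})$. So $T=T^{\perp\perp}$ by (1). The first tensor factors in (2) integrate to $Y_{S,T}$.
\end{proof}

Suppose that $X$ carries an equivalence $Y$ between $M_Sp$ and $N_Tq$. The isotypic part is an $M_{\wh S}$-$N_{\wh T}$-bimodule, so it equals $pX(S,T)$. Taking multiplicity spaces gives
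\begin{equation}\label{mult}
pX(S,T)=Y\ot_{\cZ}E .
\end{equation}
Here $\cZ$ is the centre of $M_Sp$, and $E$ is a measurable field over $\cZ$ of equivalences between $M_{\Lk S}$ and $N_{\Lk T}$.

\begin{lemma}\label{overlap}
Let $S\subset S_1$ and $p_{S,T}p_{S_1,T_1}\ne0$. Then $T\subset T_1$ and $q_{S,T}q_{S_1,T_1}\neq0$. Moreover, $X(S,T)^*X(S_1,T_1)$ lies in the closed span of $N_{\Lk T}q_{S,T}q_{S_1,T_1}N_{T_1}$.
\end{lemma}
\begin{proof}
If $M_Sp_{S,T}\prec N_{T_0}$, then $N_T\prec N_{T_0}$. So Lemma \ref{support} applies to $Q=M_Sp_{S,T}$. The product $X(S,T)^*X(S_1,T_1)$ is nonzero, and the projections $q_{S,T}$ and $q_{S_1,T_1}$ commute with $N_{\Lk T}$ and $N_{T_1}$ respectively.
\end{proof}

\begin{lemma}\label{restrict}
Let $S\subset S_1$ with $S$ visible, and let $X_1\subset X$ be an equivalence between central summands $M_{S_1}p$ and $N_{T_1}q$. Then the left supports of the spaces $X_1\cap X(S,T)$, $T\subset T_1$, add up to $p$.
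\end{lemma}
\begin{proof}
The remainder $r\le p$ commutes with $M_S$. If $r\ne0$, take $0\neq\xi\in rX(S,T)$ for some $T$. Then $\xi^*X_1\neq0$. By Lemma \ref{support}, $T\subset T_1$ and $\xi a$ is not orthogonal to $X_1$ for some $a\in N_{\Lk T}$. The expectation of $\xi a$ onto $X_1$ is a nonzero element of $r(X_1\cap X(S,T))$, a contradiction.
\end{proof}

\subsection{Visible sets}

For the rest of this section we assume that, in both graphs, the abelian vertices are undominated and have distinct stars.

\begin{proposition}\label{visible}
The visible sets are stable under intersections and under $\perp$. Every closed set is visible.
\end{proposition}
\begin{proof}
Stability under $\perp$ follows from Lemma \ref{structure}.

Suppose that $S$ is not visible, and put $p_0=1-\sum_Tp_{S,T}$. Choose $T$ minimal with $M_Sp_0\prec N_T$, and let $q_0$ be the right support of $\cR(M_Sp_0,T)$. Choose $S_0$ minimal with $N_Tq_0\prec M_{S_0}$. Let $q\le q_0$ be the left support of $\cR(N_Tq_0,S_0)$, and let $p\le p_0$ be the left support of $\cR(M_Sp_0,T)q$. These are nonzero central projections of $N_{\wh T}$ and $M_{\wh S}$. By Lemma \ref{support}, $\cR(M_Sp,T)=\cR(M_Sp_0,T)q$.

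We claim that $S_0\not\subset S$. Otherwise take $\xi\in\cR(M_Sp,T)$ and $\eta\in\cR(N_Tq,S)$ with $\xi\eta\neq0$. Then $\xi\eta\in\cR(M_S,S)=M_{\wh S}$. So $(\xi\eta)^*\xi$ belongs to $\cR(M_Sp,T)$, and it is not orthogonal to $\eta^*$. Thus the right-finite and left-finite parts of the $M_S$-$N_T$-bimodule $pL^2X$ are not orthogonal. Their projections are central in the commutant of the bimodule, so these parts intersect. This gives $pp_{S,T}\ne0$, a contradiction.

To prove that a set $S$ is visible, it is therefore enough to show that $S_0\subset S$ in this situation.

Let $S=S_1\cap S_2$ with $S_1,S_2$ visible. Choose $T_1$ with $pp_{S_1,T_1}\ne0$. As in Lemma \ref{overlap}, $T\subset T_1$ and $qq_{S_1,T_1}\ne0$. Hence $N_Tq\prec M_{S_1}$, and $S_0\subset S_1$ by Lemma \ref{support}. Likewise $S_0\subset S_2$.

Next let $S=B^\perp$, where $B\cap B^\perp=\emptyset$. By Lemma \ref{support}, $M_Bp$ is amenable relative to $N_{\Lk T}q$, which is amenable relative to $M_{\Lk S_0}$. By transitivity \cite[Proposition 2.4]{op2}, $M_Bp$ is amenable relative to $M_{\Lk S_0}$. For each $v\in B$, the group $G_B$ has a nonabelian free subgroup meeting all conjugates of $G_{\Gamma\sm\{v\}}$ trivially. Indeed, take $G_v$ if $v$ is free, and otherwise take the normal closure of $G_v$ in $G_v*G_w$, where $w\in B\sm\St v$. No direct summand of the algebra of this subgroup is amenable relative to $M_{\Gamma\sm\{v\}}$, even after cutting by a projection in its commutant. Hence $B\subset\Lk S_0$, and so $S_0\subset S$.

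In particular $v^\perp$ is visible for free $v$. For abelian $v$ we use downward induction on $\St v$. Put $W=\Lk v\cap(\Lk v)^\perp$ and $B=\Lk v\sm W$. Then $B\cap B^\perp=\emptyset$, and the vertices of $W$ are abelian with strictly larger stars. So $(\Lk v)^\perp=B^\perp\cap W^\perp$ is visible. As $v$ is undominated, this set is $W\cup\{v\}$, and $(W\cup\{v\})^\perp=v^\perp$.
\end{proof}

\begin{lemma}\label{top}
\begin{enumerate}
\item A closed set and its partners have the same height.
\item Every partner of a top vertex is a top vertex.
\item Let $\{u\}$ be closed with partner $\{w\}$. If $S\subset\Lk u$ is closed, then every partner of $S$ lies in $\Lk w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $S\subsetneq S_1$ be closed and let $T_1$ be a partner of $S_1$. Choose $T$ with $p_{S,T}p_{S_1,T_1}\neq0$. Lemma \ref{overlap} and the orthogonality in Lemma \ref{structure} give $T\subsetneq T_1$. Conclude by induction and symmetry.

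(2) A partner $T$ of a top vertex $u$ is a nonempty closed clique of abelian vertices, so it contains a top vertex $w$. Choose $S$ with $q_{S,w}q_{u,T}\ne0$. Then $S=\{u\}$ and $p_{u,w}p_{u,T}\neq0$ by Lemma \ref{overlap}, so $T=\{w\}$.

(3) We have $X(u,w)=X(\St u,\St w)$. The projections $p_{S,T}\in M_S$ and $p_{u,w}\in M_u$ are independent. So $T\subset\St w$ and $q_{S,T}q_{u,w}\ne0$. If $w\in T$, then Lemma \ref{overlap} would give $u\in S$.
\end{proof}

Let $\cP$ be a family of closed sets which is stable under $\perp$. Two members are \emph{linked} if they are joined by a sequence in $\cP$ whose consecutive terms are comparable or are exchanged by $\perp$. We call a nonempty connected set $C$ \emph{essential} if it is not a single free vertex. In that case the sets $v^\perp$ and $v^{\perp\perp}$, $v\in C$, form a linked family $\cP_C$. Each of them meets $C$, and their union is $\ov C$.

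\begin{lemma}\label{chain}
Let $\cP'$ be a linked family in $\Lambda$, and let $\cP$ be the family of all partners of its members. Let $P_1',P_2'\in\cP'$. Then $X(P_1,P_1')X(P_2,P_2')^*$ is zero unless $P_1,P_2$ are linked in $\cP$. It lies in the von Neumann algebra generated by the algebras $M_Pp_{P,P'}$ with $P'\in\cP'$ and $P$ linked to $P_1$.
\end{lemma}
\begin{proof}
If $P_1'$ and $P_2'$ are comparable or exchanged by $\perp$, this follows from Lemmas \ref{overlap} and \ref{structure}. In general join them by a sequence in $\cP'$. For each intermediate term $P'$, insert $1_N=\sum_Pq_{P,P'}$, and note that $q_{P,P'}$ lies in the weakly closed span of $X(P,P')^*X(P,P')$.
\end{proof}

\begin{lemma}\label{freevertex}
Let $x\in\Gamma$ be free, and let $T'$ be a partner of $T=\Lk x$. Then $\Lk T'$ is nonempty and is not contained in an essential component of $\Lambda\sm T'$.
\end{lemma}
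\begin{proof}
Put $p=p_{T,T'}$, a central projection of $M_T$. Since $M_xp\prec N_{T'^\perp}$, we have $\Lk T'\neq\emptyset$. Let $M^0$ be generated by $M_{\Gamma\sm\{x\}}$ and $M_x(1-p)$. Then
\[
M=M^0*_{M_T}\big((M_Tp\ot M_x)\oplus M_T(1-p)\big),
\]
so $M_xp\nprec M^0$.

Suppose that $\Lk T'$ lies in an essential component $C'$. Let $P$ be a partner of some $P'\in\cP_{C'}$. If $x\in P$, then $P^\perp\subset T$, whereas $P'^\perp\not\subset T'$. So $p_{P,P'}p=0$ by Lemma \ref{overlap}. In all cases, therefore, $M_Pp_{P,P'}\subset M^0$. By Lemma \ref{chain}, the spaces $X(P,P')$ generate an equivalence whose left algebra lies in $M^0$. Its right algebra contains $N_{\ov{C'}}$, hence $N_{T'^\perp}$. This gives $M_xp\prec M^0$, a contradiction.
\end{proof}

\section{Cutting and pasting equivalences}

We say that $X$ \emph{respects marks} if the following holds for every marked $v\in\Gamma$, and symmetrically for $\Lambda$. Consider the subbimodules of $L^2X$ which are equivalences of scale $m(v)/m(w)$ between $M_v$ and some $N_w$, where $w$ is marked with the colour of $v$. We require that their left supports have supremum $1$. If all abelian masses are $1$, we write $\Gamma\sim_t\Lambda$ when there is an equivalence of scale $t$ which respects marks.

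This property is stable under inverses and composition. By Lemma \ref{restrict} it passes to equivalences between parabolic subalgebras contained in $X$. It is inherited when equivalences are glued, provided that every marked vertex lies in one of the pieces. Finally, carrying $Y$ and respecting marks are both witnessed by countably many elements $\xi$ satisfying $a\xi=\xi\theta(a)$ for an isomorphism $\theta$ between corners. So both properties pass to almost every fibre in a disintegration over vertex algebras not involved in $\theta$.

\subsection{Gluing along links}

We say that $\Gamma$ is \emph{assembled} from subgraphs $H_i$, called blocks, along a family $\cT$ of subsets if the following holds. The blocks and the members of $\cT$ are the vertices of a bipartite tree. Every block adjacent to $T$ contains $T$ and a vertex of $\Lk T$. The graph $\Gamma$ is obtained by gluing these blocks along $T$, and attaching finitely many extra vertices with link $T$, for each $T\in\cT$. At each $T$ there are at least two blocks or extra vertices in all.

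\begin{proposition}\label{glue}
Let $\Gamma$ and $\Lambda$ be assembled from $(H_i)$ and $(H'_j)$ along $\cT$ and $\cT'$. Let $(Y_{T,T'})$ be an equivalence between $\bigoplus_{\cT}M_T$ and $\bigoplus_{\cT'}N_{T'}$. Let $(X_{ij})$ be an equivalence of scale $t$ between $\bigoplus M_{H_i}$ and $\bigoplus N_{H'_j}$. Suppose that for every edge $(T,i)$ the left supports of the $Y_{T,T'}$-isotypic parts of $X_{ij}$, over all edges $(T',j)$, add up to $1$, and symmetrically. Then some equivalence of scale $t$ between $M_\Gamma$ and $N_\Lambda$ contains every $X_{ij}$.
\end{proposition}
\begin{proof}
The algebra $M_\Gamma$ is the amalgamated free product of a tree of algebras. It has $M_{H_i}$ at the vertex $i$ and $M_T\ot M_{H_i\cap\Lk T}$ at the edge $(T,i)$. At the vertex $T$ it has $M_T\ot P_T$, where $P_T$ is the free product of the adjacent algebras $M_{H_i\cap\Lk T}$ and of the extra vertex algebras.

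The isotypic parts form an equivalence of scale $t$ between the sums of the edge algebras. For fixed $T,T'$, they have the form $Y_{T,T'}\ot_{\cZ}E$ as in \eqref{mult}. Here $E$ is a field of equivalences between $\bigoplus_iM_{H_i\cap\Lk T}$ and $\bigoplus_jN_{H'_j\cap\Lk T'}$, and each fibre has a scale determined by $t$ and $Y_{T,T'}$. By Lemma \ref{freeprod}, $E$ extends to a field of equivalences between $P_T$ and $P_{T'}$ with the same scales. Tensor it with $Y_{T,T'}$ and apply Lemma \ref{tree}.
\end{proof}

\begin{corollary}\label{moveI}
If $L$ separates two vertices of $\Lk L$, then adding a free vertex with link $L$ gives a $\sim_1$-equivalent graph. For $\Gamma$ as in Theorem \ref{thmA}, we have $\rL(A_\Gamma)\cong M_{\Gamma^{\red}}$.
\end{corollary}
\begin{proof}
For the first assertion, apply Proposition \ref{glue} to the identity equivalences of two blocks meeting in $L$. With the single block $\Gamma\sm\{v\}$, the proposition turns a dominated abelian vertex $v$ into a free one. The identifications of vertices in $\Gamma^{\red}$ use $\sA\ot\sA\cong\sA$ and $\sF*\sF\cong\sF$.
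\end{proof}

\subsection{Cutting around a hub}

Let $X$ have scale $t$, and keep the assumptions of Section 3.2. A \emph{hub} $U\subset\Gamma$ is either a nonempty set of top vertices or a single free vertex $u$ with $u^{\perp\perp}=\{u\}$. We require that $L=\partial D(u)$ be independent of $u\in U$, and that $L$ be the link of a free vertex if $|U|>1$. The sets $D(u)=\St u\sm L$ are then distinct components of $\Gamma\sm L$. Put $R=\Gamma\sm\bigcup_{u\in U}\St u$, so that $\partial R=L$.

A component $C$ of $R$ is \emph{loose} if it meets $\Lk\partial C$, and \emph{tight} otherwise. Tight components are essential. Let $\cT$ be the family of boundaries of loose components. Its members are closed, since $\partial C=u^\perp\cap v^\perp$ for $u\in U$ and $v\in C\cap\Lk\partial C$.

We fix hubs $U\subset\Gamma$ and $U'\subset\Lambda$ such that all partners of vertices of $U$ are vertices of $U'$, and conversely. Primes denote the corresponding objects in $\Lambda$.

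\begin{lemma}\label{pieces}
\begin{enumerate}
\item There is an equivalence $(X_{C,C'})$ of scale $t$ between $\bigoplus M_{\ov C}$ and $\bigoplus N_{\ov{C'}}$, summed over the essential components of $R$ and $R'$, with $X_{C,C'}\subset X$.
\item For these components $\partial C$ is visible, and $X_{C,C'}\cap X(\partial C,\partial C')$ has the same supports as $X_{C,C'}$. If it is nonzero and $C$ is tight, then $C'$ is tight, and it is an equivalence $Y_{C,C'}$ of scale $t$ between central summands of $M_{\partial C}$ and $N_{\partial C'}$.
\item Every partner of a member of $\cT$ belongs to $\cT'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Call a closed set $P$ \emph{outer} if $P$ and $P^\perp$ both meet $R$. This holds exactly when neither lies in a star $\St u$, $u\in U$, because a set meeting two of the $D(u)$ has its $\perp$ inside $L$. By Lemma \ref{overlap}, partners of outer sets are outer.

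Each vertex of $P$ is equal or adjacent to each vertex of $P^\perp$. So an outer set $P$ determines an essential component $C$ with $P\cup P^\perp\subset\ov C$, and $P$ contains $v^{\perp\perp}$ for some $v\in C$. The linked classes of outer sets therefore correspond to the essential components. Let $X_{C,C'}$ be generated by the spaces $X(P,P')$ with $P,P'$ in the classes of $C,C'$. Lemma \ref{chain} and its symmetric version give (1).

(2) By (1), $\ov C$ is visible, and hence so is $\partial C=\ov C\cap\St u$. Suppose that $X_{C,C'}$ meets $X(\partial C,T')$ nontrivially. By Lemma \ref{overlap}, $T'$ lies in $\ov{C'}$ and in the star of a vertex of $U'$, so $T'\subset\partial C'$. By symmetry and Lemma \ref{restrict}, there is $T\subset\partial C$ with $q_{\partial C,T'}q_{T,\partial C'}\ne0$. Lemma \ref{overlap} forces $T=\partial C$, and orthogonality then forces $T'=\partial C'$. The statement about supports now follows from Lemma \ref{restrict}.

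The intersection is an equivalence between central summands of $M_{\partial C}\ot M_{C\cap\Lk\partial C}$ and $N_{\partial C'}\ot N_{C'\cap\Lk\partial C'}$. It is spanned by bimodules that are finite over $M_{\partial C}$ and $N_{\partial C'}$. So if one of the second tensor factors is trivial, so is the other.

(3) For essential components this follows from (1) and (2). Let $T=\Lk x$, where $\{x\}$ is an inessential component of $R$, and let $T'$ be a partner. By Lemma \ref{top}, $T'\subset\Lk w$ for every $w\in U'$. The component of $w$ in $\Lambda\sm T'$ is essential. Otherwise $T'=w^\perp$, so $T=u^\perp$ and $x\in u^{\perp\perp}$ for some $u\in U$. By Lemma \ref{freevertex}, $\Lk T'$ meets another component $C'$ of $\Lambda\sm T'$. If $|U'|>1$ and $T'=L'$, then $T'\in\cT'$ by the definition of a hub. In the other cases $(\Lambda\sm R')\sm T'$ is connected, so $C'$ is a loose component of $R'$ with boundary $T'$.
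\end{proof}

The \emph{boundary equivalences} of $X$ are the $Y_{T,T'}$ with $T\in\cT$ and the $Y_{C,C'}$ with $C$ tight. They are all carried by $X$.

Let $Y=Y_{C,C'}$ be an equivalence between $M_Tp$ and $N_{T'}q$ of the second kind. Let $X_1$ be any equivalence of scale $t$, between algebras of graphs containing $T$ and $T'$, which carries $Y$. Write $pX_1(T,T')=Y\ot_{\cZ}E$, and let $\beta$ be the induced isomorphism of centres. The fibres of $E$ have scale $1$. Now $X_1$ contains $Y$ if and only if $E$ contains a unitary. By comparison of centre-valued traces, this happens if and only if the fibres of $E$ induce trace-preserving isomorphisms of centres. Thus
\begin{equation}\label{density}
X_1\text{ contains }Y\iff\text{the density of $\tau\circ\beta$ on $M_{Z(T)}p$ belongs to $M_T$.}
\end{equation}
In particular the right-hand side holds for $X$ itself.

Let $\wt\Gamma$ be obtained from $\Gamma$ by replacing $\bigcup_{u\in U}D(u)$ with any graph having no edges to $R$. We assume that $\wt H=\wt\Gamma\sm R$ has a vertex adjacent to all of $L$. Let $\wt\Lambda$ and $\wt H'$ be obtained similarly. For $T\subset L$, write $\wt Z(T)$ for $Z(T)$ computed in $\wt\Gamma$. This set lies in $\wt H$.

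\begin{proposition}\label{replace}
Let $X_0$ be an equivalence of scale $t$ between $M_{\wt H}$ and $N_{\wt H'}$ which carries all boundary equivalences of $X$. Assume, for each $Y_{C,C'}$ as above, the following condition or its symmetric version.
\begin{enumerate}
\item[(J)] If $\alpha$ is the isomorphism of centres induced by $pX_0(T,T')$, then the density of $\tau\circ\alpha$ on $M_{\wt Z(T)}p$ belongs to $M_T$.
\end{enumerate}
Then some equivalence of scale $t$ between $M_{\wt\Gamma}$ and $N_{\wt\Lambda}$ contains $X_0$ and every $X_{C,C'}$.
\end{proposition}
\begin{proof}
First attach all loose components by Proposition \ref{glue}. The blocks are $\wt H$ and the sets $\ov C$ with $C$ loose and essential. They are glued along $\cT$, and the inessential components are the extra vertices. The hypotheses hold by Lemma \ref{pieces}.

Then attach the tight components in increasing order of the height of $(\partial C)^\perp$ in $\Gamma$, all those of a given height at once. By Lemma \ref{top}, $X_{C,C'}\neq0$ only if $C$ and $C'$ are attached at the same stage. Let $X_1$ be the equivalence obtained before this stage, and let $T=\partial C$. If $\Lk T$ meets a tight component $C_1$, then $(\partial C_1)^\perp\subsetneq T^\perp$. So all of $\Lk T$ is already present, and the same holds for $T'$. As $X_1$ contains $X_0$, it carries $Y_{C,C'}$ and induces $\alpha$ on $M_{\wt Z(T)}p$. By (J) and \eqref{density}, $X_1$ contains $Y_{C,C'}$. Apply Lemma \ref{tree} to the stars with $X_1$ at the centre, $(Y_{C,C'})$ on the edges and $(X_{C,C'})$ at the leaves.
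\end{proof}

Every undominated vertex of $R$ lies in an essential component. So for reduced graphs, the new equivalence respects marks if $X$ and $X_0$ do.

\section{Graphs without abelian vertices}

In this section all vertices are free. Then every $M_S$ is a factor, $S^\perp=\Lk S$, and a visible set has a unique partner. A function $\lambda$ is balanced if and only if there is a function $\mu$ on sets of vertices such that
\begin{enumerate}[label=(B\arabic*)]
\item $\mu(T)=\lambda(v)+\mu(T\cup\{v\})$ for every $v\in\Lk T$;
\item $\mu(T)=0$ for every tied $T$.
\end{enumerate}

\subsection{Amplifications are balanced}

\begin{proposition}\label{necessary}
Let $\Gamma\sim_t\Lambda$ be reduced and saturated. Then there are a colour-preserving isomorphism $\varphi:\Gamma\to\Lambda$ and a balanced $\lambda$ such that $e^{|\lambda|}=t$ and $e^{\lambda(v)}=m(v)/m(\varphi(v))$ for all marked $v$.
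\end{proposition}
\begin{proof}
Let $T'$ be the partner of $\Lk v$. By Lemma \ref{freevertex}, either $\Lk T'$ meets two components of $\Lambda\sm T'$, or it is a single vertex with link $T'$. As $\Lambda$ is saturated and reduced, in both cases $T'=\Lk\varphi(v)$ for a unique vertex $\varphi(v)$. By symmetry $\varphi$ is bijective. It is an isomorphism, because $v$ and $w$ are adjacent exactly when $v^{\perp\perp}\subset w^\perp$. A marked vertex has $v^{\perp\perp}=\{v\}$, so its partner is $\varphi(v)$.

For visible $S$ with partner $S'$, write $X(S,S')=K_S\ot K_{\Lk S}$ as in Lemma \ref{structure}. Let $\sigma(S)$ be the logarithm of the scale of $K_S$. For visible $S\subset S_1$, Lemma \ref{restrict} gives $K_{S_1}(S,S')\neq0$. By Lemma \ref{structure}, this is a copy of $K_S\ot K_{S_1\cap\Lk S}$ with the same units as $K_{S_1}$. Hence
\begin{equation}\label{additive}
\sigma(S_1)=\sigma(S)+\sigma(S_1\cap\Lk S).
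\end{equation}
Put $\lambda(v)=\sigma(v^{\perp\perp})$ and $\mu(T)=\sigma(\Lk T)$. Then $\mu(\emptyset)=\log t$, and (B1) is \eqref{additive} for $v^{\perp\perp}\subset\Lk T$.

For (B2), we may assume that $\Lk T\neq\emptyset$. The connected set $C$ which ties $T$ then has at least two vertices. Lemma \ref{chain}, applied to $\cP_C$ and $\cP_{\varphi(C)}$, shows that $\ov C$ is visible. Since $\Lk\ov C=\emptyset$, we get $\sigma(\ov C)=\log t$. The visible set $S=\ov C\cap T^{\perp\perp}$ has $\Lk S=\Lk T$, which misses $\ov C$. So \eqref{additive} gives first $\sigma(S)=\log t$ and then $\sigma(\Lk T)=0$.
\end{proof}

\subsection{Balanced functions are realizable}

Call $\lambda:\Gamma\to\mathbb R$ \emph{realizable} if $M_\Gamma$ has a self-equivalence of scale $e^{|\lambda|}$ which carries, for every undominated $v$, a self-equivalence of $M_v$ of scale $e^{\lambda(v)}$. The realizable balanced functions form an additive group. We will enlarge the graph until a given balanced function is a sum of elementary ones.

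\begin{lemma}\label{elementary}
All real multiples of the following functions are balanced and realizable.
\begin{enumerate}
\item $1_y$, where $\St y=\Gamma$.
\item $1_z-1_w$, where $\St z=\St w$.
\item $1_z+1_y-1_{z_1}-1_{z_2}$, where $\St y=\Gamma$, $\St z_i=\Gamma\sm C_i$, $\St z=\Gamma\sm(C_1\cup C_2)$.
\item $1_{z_1}+1_{z_2}$, where $\St z_i=\Gamma\sm C_i$, $z_1\in C_2$, $z_2\in C_1$.
\end{enumerate}
In (3) and (4), $C_1$ and $C_2$ are disjoint nonempty sets with no edges between them.
\end{lemma}
\begin{proof}
Let $c(T)=\{v\in T\mid T\subset\St v\}$. Let $\chi(T)$ be $1$ if $T$ meets both $C_1$ and $C_2$, and $0$ otherwise. Put $\mu(T)=g(T)-\sum_{v\in c(T)}\lambda(v)$, where $g$ is $1$, $0$, $\chi$, $1-\chi$ in the four cases. For $v\in\Lk T$ we have $c(T\cup\{v\})=c(T)\cup\{v\}$ and $g(T\cup\{v\})=g(T)$. This gives (B1).

Let $T$ be tied by $C$, where we take $C=\Gamma$ if $\Lk T=\emptyset$. Then $v\in c(T)$ if and only if $v\in\ov C$ and $T\subset\St v$. This gives (B2) in cases (1) and (2). In the other cases, $z_i\notin c(T)$ exactly when $T$ meets $C_i$ or $C\subset C_i$. So $c(T)$ misses both $z_1$ and $z_2$ exactly when $\chi(T)=1$. In (3), $c(T)$ contains $z$ exactly when it contains both $z_i$. In (4) it never contains both. This gives (B2).

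We now realize $s\lambda$. For $v$ in the support, choose a self-equivalence $K_v$ of $\sF$ of scale $e^{s\lambda(v)}$. Case (1) is clear. In case (2), $K_z\ot K_w$ has scale $1$, so it comes from an automorphism of $M_z\ot M_w$, which extends by the identity. In case (4), apply Proposition \ref{glue} to the equivalences $K_{z_i}\ot\mathrm{id}$ of the blocks $\St z_i$.

In case (3), $M_\Gamma$ is the free product of $M_{\Gamma\sm C_2}$ and $M_{\Gamma\sm C_1}$ over $M_{\St z}$. In $\Gamma\sm C_2$, the pairs $z,z_1$ and $y,z_2$ have equal stars, so (2) gives an automorphism. In $\Gamma\sm C_1$, use the pairs $z,z_2$ and $y,z_1$. On $M_{\{z,y,z_1,z_2\}}$ both automorphisms implement $K_z\ot K_y\ot K_{z_1}\ot K_{z_2}$, so they differ by an inner automorphism of this factor. After correcting one of them, they agree on $M_{\St z}$ and can be amalgamated.
\end{proof}

Let $z\in\Gamma$, and let $C_1$ be a possibly empty union of components of $\Gamma\sm\St z$. The \emph{enlargement} $\Gamma'=\Gamma\cup\{z_1\}$ is defined by $\Lk z_1=\Gamma\sm C_1$. Note that $\partial C_1\subset\Lk z$.

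\begin{lemma}\label{enlarge}
If $\lambda$ is balanced on $\Gamma$, then its extension $\lambda'$ by zero is balanced on $\Gamma'$, and $|\lambda'|=|\lambda|$. If $\lambda'$ is realizable, so is $\lambda$.
\end{lemma}
\begin{proof}
For $T'\subset\Gamma'$ put $T=T'\sm\{z_1\}$. Let $T^*=T\cup\{z\}$ if $z_1\in T'$ and $T$ meets $C_1$, and let $T^*=T$ otherwise. Define $\mu'(T')=\mu(T^*)$. Condition (B1) holds because, when $T$ meets $C_1$, every vertex of $\Lk T\sm C_1$ is adjacent to $z$.

For (B2) we show that $T^*$ is tied in $\Gamma$ whenever $T'$ is tied in $\Gamma'$. The set $\Lk T$ is computed in $\Gamma$. We use the following observation: if $T$ misses $C_1$ and $\Lk T$ meets $C_1$, then $z\in\Lk T$. It shows that $\Lk T'=\emptyset$ implies $\Lk T^*=\emptyset$. So assume that $\Lk T'\ne\emptyset$ and that $T'$ is tied by $C$.

Suppose that $z_1\notin C$. We claim that $C$ ties $T^*$. This is clear if $z_1\notin T'$. If $z_1\in T'$, then $C\not\subset C_1$, so $z\in\ov C$ as soon as $\ov C$ meets $C_1$. Also $\Lk T\cap\ov C\subset C_1$. If $T$ meets $C_1$, it follows that $C$ ties $T\cup\{z\}$. If not, the observation gives $\Lk T\cap\ov C=\emptyset$.

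Suppose that $z_1\in C$. Then $\Lk T'\subset C_1$, so $T'=T\subset\ov{C_1}$. The set $C_0=\{z\}\cup(C\cap\ov{C_1})$ is connected, $\partial C_1\subset\ov{C_0}$, and $\ov{C_0}\cap C_1=\ov C\cap C_1$. So $C_0$ ties $T$.

Now let $X$ realize $\lambda'$. The vertex $z_1$ is undominated, so $U=U'=\{z_1\}$ are hubs with $L=\partial C_1$. We have $X(z_1,z_1)=K\ot X_0$, where $K$ has scale $1$ and $X_0$ is a self-equivalence of $M_{\Lk z_1}$. By Lemma \ref{restrict}, $X_0$ carries the boundary equivalences. Condition (J) is vacuous, and $z$ is adjacent to all of $L$. So Proposition \ref{replace}, with $\wt H=\Lk z_1$, gives a self-equivalence of $M_\Gamma$ of scale $e^{|\lambda|}$. A vertex dominated by $z_1$ is dominated by $z$. Hence every undominated vertex of $\Gamma$ is undominated in $\Gamma'$, and lies in $\wt H$ or in an essential component. By Lemma \ref{restrict}, the new equivalence realizes $\lambda$.
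\end{proof}

\begin{proposition}\label{sufficient}
Every balanced function is realizable.
\end{proposition}
\begin{proof}
Fix a graph $\Gamma_0$, and consider all graphs $\Gamma$ obtained from it by successive enlargements. In these, the star of each vertex contains the star of a vertex of $\Gamma_0$. So every component of the complement of a star meets $\Gamma_0$. We use induction on
\[
\Phi(\lambda)=\sum_{\lambda(z)\ne0}|\Gamma_0\sm\St z|^2 .
\]
By Lemma \ref{elementary} (1), we may assume that $\St z\neq\Gamma$ for all $z$ in the support of $\lambda$, and that $\lambda\ne0$.

Suppose that $\Gamma\sm\St z$ is disconnected for some $z$ in the support. Write it as a disjoint union of two nonempty unions of components $C_1,C_2$. Make three enlargements to obtain $y,z_1,z_2$ as in Lemma \ref{elementary} (3), and subtract $\lambda(z)$ times that function. This decreases $\Phi$, and we conclude by Lemma \ref{enlarge}. If two vertices of the support have the same star, Lemma \ref{elementary} (2) decreases $\Phi$.

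In the remaining case, choose $z$ in the support with $C_1=\Gamma\sm\St z$ maximal. Put $L=\partial C_1$ and $C_2=\Gamma\sm\ov{C_1}$. By maximality, $z$ is the only vertex of the support in $C_2$. A maximal clique of $\Lk L$ through $z$ lies in $C_2$, so $\mu(L)=\lambda(z)\neq0$. Hence $L$ is not tied, and $\Lk L$ meets $C_1$. A maximal clique of $C_1\cap\Lk L$ also has sum $\mu(L)$, so it contains a vertex $w$ of the support. The set $\Gamma\sm\St w$ is connected, contains $C_2$ and misses $L$. So it equals $C_2$. By Lemma \ref{elementary} (4) we may subtract $\lambda(z)(1_z+1_w)$, which decreases $\Phi$.
\end{proof}

\section{Proof of the classification}

In this section graphs are reduced. In Sections 6.1 and 6.2 they are also saturated, with abelian masses $1$. Saturation is harmless by Lemma \ref{reduced} and Corollary \ref{moveI}.

\subsection{Top vertices}

Let $X$ witness $\Gamma\sim_t\Lambda$, and let $u,w$ be top vertices which are partners. Then $X(u,w)$ identifies $M_up_{u,w}$ with $N_wq_{u,w}$. Let $J(x)$ be the density of the second trace with respect to the first. Over this centre, $X(u,w)$ disintegrates into equivalences $K(x)$ of scale $tJ(x)$ between the factors $M_{\Lk u}$ and $N_{\Lk w}$. By Lemma \ref{restrict}, almost every $K(x)$ respects marks. It also carries any given equivalence which $X$ carries between visible subsets of $\Lk u$ and $\Lk w$.

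For top vertices $u_1,u_2\in\Gamma$ with $\partial D(u_1)=\partial D(u_2)=L$, a \emph{comparison} is an equivalence between $M_{\Lk u_1}$ and $M_{\Lk u_2}$ which respects marks and carries the identity of $M_L$.

\begin{lemma}\label{siblings}
If top vertices $u_1\ne u_2$ have a common partner, then $\partial D(u_1)=\partial D(u_2)=L$ and there is a comparison between them. If a comparison exists, then for all $T\subset L$ and $b\in L$,
\begin{equation}\label{regular}
\Lk T\cap\Lk u_1\subset b^\perp\iff\Lk T\cap\Lk u_2\subset b^\perp .
\end{equation}
\end{lemma}
\begin{proof}
Let $w$ be the common partner. The projections $p_{u_i,w}$ have nonzero product, while the $q_{u_i,w}$ are orthogonal. So $u_2\notin\St u_1$ by Lemma \ref{overlap}. Thus $L=u_1^\perp\cap u_2^\perp$ lies in $\partial D(u_1)$. Conversely, any $a\in\partial D(u_1)$ has a neighbour $v\notin\St u_1$. The closed set $v^\perp\cap u_1^\perp$ contains $a$ and lies in $\Lk u_1$. By Lemma \ref{top} (3), used twice, it lies in $\Lk u_2$. So $\partial D(u_1)=L$, and likewise for $u_2$.

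Generic fibres $K_1$ and $K_2$ of $X(u_1,w)$ and $X(u_2,w)$ both carry all the equivalences $Y_{L,L'}$. So $K_1K_2^{-1}$ is a comparison.

Embed $M_L$ diagonally in the linking algebra $\mathcal K$ of a comparison. The two units have central support one in $M_L'\cap\mathcal K$. Hence the equality
\[
M_{T\cap T^\perp}\vee(M_{T\cup\{b\}}'\cap\mathcal K)=M_T'\cap\mathcal K
\]
holds in one corner if and only if it holds in the other. This is \eqref{regular}.
\end{proof}

\subsection{Removing abelian vertices}

Call a hub $U=\{u_1,\dots,u_k\}$ of top vertices \emph{regular} if \eqref{regular} holds for every pair in it. We number it so that $D(u_1)$ has the fewest abelian vertices. For $s=(s_1,\dots,s_k)\in\mathbb R_{>0}^k$ with $s_1=1$, and for $m>0$, define three graphs.
\begin{itemize}
\item $\Gamma^\flat$ is obtained by turning the $u_i$ into marked free vertices of mass $1$, with distinct new colours.
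\item $\Gamma^\flat(s)$ is obtained from $\Gamma^\flat$ by replacing each $D(u_i)$ with a copy of $D(u_1)$. The $i$-th copy of $u_1$ has mass $s_i$ and the colour of $u_i$.
\item $\Gamma_1(m)$ is obtained from $\Gamma^\flat$ by deleting $D(u_2),\dots,D(u_k)$ and giving $u_1$ mass $m$.
\end{itemize}
All three have fewer abelian vertices than $\Gamma$. They are reduced: by \eqref{regular}, the deletion does not change the relation $\Lk v\subset w^\perp$, and duplication is treated as in Lemma \ref{reduced}. For a regular hub $U'=\{w_1,\dots,w_l\}$ of $\Lambda$ we use the same notation, giving $w_1$ the colour of $u_1$.

\begin{proposition}\label{descent}
\begin{enumerate}
\item Suppose that $\Gamma$ has an abelian vertex. Then $\Gamma\sim_t\Lambda$ if and only if there are regular hubs $U,U'$ and tuples $s,s'$, with sums $m,m'$, such that
\begin{equation}\label{three}
\Gamma^\flat\sim_1\Gamma^\flat(s),\qquad\Lambda^\flat\sim_1\Lambda^\flat(s'),\qquad\Gamma_1(m)\sim_t\Lambda_1(m').
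\end{equation}
\item Regard $t$ and the masses of the marked vertices as variables. Then $\Gamma\sim_t\Lambda$ is a semialgebraic condition over $\mathbb Q$, which can be computed from the two graphs.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove both parts by induction on the larger of the two numbers of abelian vertices. If there are none, (2) follows from Propositions \ref{necessary} and \ref{sufficient}, since the balanced functions form a rational subspace. Otherwise (2) follows from (1), the induction hypothesis and the Tarski--Seidenberg theorem. So it remains to prove (1).

\emph{Necessity.} Let $X$ witness $\Gamma\sim_t\Lambda$. Starting from one top vertex and taking partners repeatedly, we obtain sets $U$ and $U'$. By Lemmas \ref{top} and \ref{siblings} and by saturation, they are regular hubs. Choose comparisons $K_i$ from $u_i$ to $u_1$, of scale $s_i$, with $K_1$ the identity. Choose $K'_j$ and $s_j'$ similarly. Tensor $K_i$ with a self-equivalence of $\sF$ of scale $1/s_i$, and glue these along $L$ to the identity of $M_{R\cup L}$ by Proposition \ref{glue}. This gives $\Gamma^\flat\sim_1\Gamma^\flat(s)$, which is trivial if $k=1$. The same argument applies to $\Lambda$.

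Let $K(x)$ be a generic fibre of $X(u_i,w_j)$. Then $K_i^{-1}K(x)K_j'$ is an equivalence between $M_{\Lk u_1}$ and $N_{\Lk w_1}$ of scale $tr(x)$, where
\[
r(x)=J(x)s_j'/s_i .
\]
Its tensor product with a self-equivalence of $\sF$ of scale $1/r(x)$ is an equivalence $X_0$ of scale $t$ between the stars of $u_1$ in $\Gamma_1(1)$ and of $w_1$ in $\Lambda_1(r(x))$. It respects marks and carries the boundary equivalences of $X$.

We check (J). We have $\wt Z(T)=Z(T)\sm U$. This is clear if $k=1$. If $k>1$, both sets lie in $L$ and they agree by \eqref{regular}. The comparisons act trivially on the algebras of these sets, and on those of their analogues in $\Lambda$. So on $M_{\wt Z(T)}p$ the map $\alpha$ is the fibre at $x$ of the map $\beta$ induced by $X$. Its density is a constant multiple of that of $\beta$, which belongs to $M_T$ by \eqref{density}.

Proposition \ref{replace} now gives $\Gamma_1(1)\sim_t\Lambda_1(r(x))$ for almost every $x$. The set $I$ of all $r$ with $\Gamma_1(1)\sim_t\Lambda_1(r)$ is a coset of a subgroup of $\mathbb R_{>0}$. It is semialgebraic by induction, so it is a point or all of $\mathbb R_{>0}$. Moreover
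\[
\sum_{i,j}s_i\int_{p_{u_i,w_j}}r(x)\,dx=\sum_{i,j}s_j'\tau(q_{u_i,w_j})=m' .
\]
So $m'/m$ is an average of elements of $I$, and hence lies in $I$. Only the ratio of the two masses matters, so $\Gamma_1(m)\sim_t\Lambda_1(m')$.

\emph{Sufficiency.} An equivalence witnessing $\Gamma^\flat\sim_1\Gamma^\flat(s)$ splits at $u_i$, by Lemma \ref{structure}. This gives an equivalence of scale $s_i$ between $M_{\Lk u_i}$ and $M_{\Lk u_1}$. If $k>1$, then $L$ is closed and is its own only partner by Lemma \ref{top}. So all these equivalences carry the same $Y_{L,L}$. Composing with the inverse of the first one gives comparisons $K_i$ of scale $s_i$, with $K_1$ the identity. We obtain $K_j'$ in the same way.

Let $X$ witness $\Gamma_1(m)\sim_t\Lambda_1(m')$, with hubs $\{u_1\}$ and $\{w_1\}$. It gives an equivalence $K$ of scale $tm'/m$ between the links of $u_1$ and $w_1$. Return to $\Gamma$ and $\Lambda$, and choose partitions of unity $(p_{ij})_j$ in $M_{u_i}$ and $(q_{ij})_i$ in $N_{w_j}$ with
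\[
\tau(p_{ij})=s'_j/m',\qquad\tau(q_{ij})=s_i/m .
\]
Choose isomorphisms $M_{u_i}p_{ij}\cong N_{w_j}q_{ij}$ of constant density, and tensor them with $K_iKK_j'^{-1}$. The latter has scale $t\tau(q_{ij})/\tau(p_{ij})$. So we obtain an equivalence $(X_{ij})$ of scale $t$ between $\bigoplus M_{\St u_i}$ and $\bigoplus N_{\St w_j}$.

If $k=l=1$, this is an equivalence $X_0$ as in Proposition \ref{replace}. Condition (J) holds because $\alpha$ is $\beta$, or the tensor product of $\beta$ with a trace-preserving map. Hence $\Gamma\sim_t\Lambda$.

Otherwise we may assume that $l>1$, so that $L'\in\cT'$. Let $\cT_0\subset\cT$ be the set of partners of $L'$. All members of $\cT'$ lie in $L'$. By comparing heights, $L'$ is the only partner of each member of $\cT_0$, and $\cT_0=\{L\}$ if $k>1$. We can therefore apply Proposition \ref{glue} to $(X_{ij})$ along $\cT_0$ and $\{L'\}$, with one extra free vertex at each of these sets. The resulting $X_0$ carries the boundary equivalences of $X$.

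Here we verify (J) on the side of $\Lambda$. We have $\wt Z(T')\subset Z(T')\subset L'$, and $Z(T)\subset L$ if $k>1$. The comparisons act trivially on these algebras, so $\alpha^{-1}$ agrees with $\beta^{-1}$ on $N_{\wt Z(T')}q$. Proposition \ref{replace} gives $\Gamma\sim_t\Lambda$ up to the extra vertices, which we remove by Corollary \ref{moveI}.
\end{proof}

\subsection{Realizing the moves}

Sequences of moves pass through graphs with arbitrary masses, which the algebra $M_\Gamma$ does not record. We record them by auxiliary vertices. Let $\Gamma^+$ be obtained from $\Gamma$ by adding, for each abelian $u$, a marked free vertex $u^+$ with the same star as $u$ and with mass $m(u)$. All the $u^+$ get one new colour, and the abelian masses are reset to $1$.

\begin{lemma}\label{plus}
If $\Lambda$ is obtained from $\Gamma$ by a move of scale $t$, then $\Gamma^+\sim_t\Lambda^+$.
\end{lemma}
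\begin{proof}
For move (I), use Corollary \ref{moveI}.

For move (II), let $m(u)=m_1+m_2$. Split $M_u$ into two summands of traces $m_i/m(u)$, and identify each with $\sA$. Tensor the $i$-th identification with a self-equivalence of $M_{u^+}$ of scale $m(u)/m_i$, and with the identity on the rest of $\St u$. This is an equivalence of scale $1$ between $M_{\St u}$ and the sum of two copies of it, and it respects marks. Glue it to the identity of $M_{\Gamma^+\sm D(u)}$ by Proposition \ref{glue}.

For move (III), apply Proposition \ref{sufficient} to the subgraph of free vertices of $\Gamma^+$. This is a copy of $\Gamma$, and its marked vertices are undominated. Then add the abelian vertices one at a time. To add $u$, glue the current equivalence $X$ to $X(u^+,u^+)\ot\sA$ along $X(u^+,u^+)$, by Lemma \ref{tree}.
\end{proof}

\begin{lemma}\label{minus}
If all abelian masses of $\Gamma$ and $\Lambda$ are $1$ and $\Gamma^+\sim_t\Lambda^+$, then $\Gamma\sim_t\Lambda$.
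\end{lemma}
\begin{proof}
We prove the more general statement in which vertices $v^+$ of mass $1$ are also added at all marked vertices of some specified colours. We use induction on the larger number of abelian vertices. We may assume that $\Gamma,\Lambda$ are saturated, and then so are $\Gamma^+,\Lambda^+$. For a set $T$ of vertices, let $T^+$ be $T$ together with its auxiliary vertices.

If there are no abelian vertices, Proposition \ref{necessary} gives an isomorphism $\Gamma^+\to\Lambda^+$ and a balanced function $\lambda$. The isomorphism maps $\Gamma$ onto $\Lambda$, and $\lambda$ vanishes at the auxiliary vertices. The function $T\mapsto\mu(T^+)$ shows that $\lambda|_\Gamma$ is balanced. So $\Gamma\sim_t\Lambda$ by Proposition \ref{sufficient}.

Otherwise apply Proposition \ref{descent} to $\Gamma^+$ and $\Lambda^+$. Their regular hubs are regular in $\Gamma$ and $\Lambda$, by \eqref{regular} for the sets $T^+$. The graphs in \eqref{three} are those for $\Gamma,\Lambda$ with auxiliary vertices added, now also at the new colours. By induction, \eqref{three} holds for $\Gamma$ and $\Lambda$. Proposition \ref{descent} gives $\Gamma\sim_t\Lambda$.
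\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmA}}]
By Corollary \ref{moveI}, it suffices to prove the following for reduced graphs with abelian masses $1$: we have $\Gamma\sim_t\Lambda$ if and only if they are related by moves of total scale $t$. The ``if'' part follows from Lemmas \ref{reduced}, \ref{plus} and \ref{minus}.

For the converse, saturate both graphs and use induction on the larger number of abelian vertices. If there are none, Proposition \ref{necessary} gives a single move (III). Otherwise the three relations \eqref{three} are realized by moves, by induction. These remain moves when the newly marked vertices are regarded as abelian again. With this convention, $\Gamma^\flat=\Gamma$, and $\Gamma^\flat(s)$ is obtained from $\Gamma_1(m)$ by moves (II). The same holds for $\Lambda$. So we obtain a chain of moves
\[
\Gamma\to\Gamma^\flat(s)\to\Gamma_1(m)\to\Lambda_1(m')\to\Lambda^\flat(s')\to\Lambda
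\]
of total scale $t$.
\end{proof}

\section{Applications}

\begin{proof}[\textbf{Proof of Theorem \ref{thmB}}]
If $\Gamma$ has vertices adjacent to all the others, then $\rL(A_\Gamma)=\sA\ot P$, where $P$ is the factor of the remaining graph, or $\mathbb C$. Two such algebras are isomorphic exactly when their fibres $P$ are. So we may assume that both algebras are $\mathrm{II}_1$ factors. By Proposition \ref{descent} (2), the set of $t$ with $\rL(A_\Gamma)^t\cong\rL(A_\Lambda)$ is a computable semialgebraic set. We can thus decide whether it contains $1$ and whether it is empty. For $\Gamma=\Lambda$ it is a semialgebraic subgroup of $\mathbb R_{>0}$, so it is trivial or the whole group.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corC}}]
The abelian vertices of $\Gamma^{\red}$ span $\Gamma^\circ$. The free vertices are leaves, and every leaf of $\Gamma^\circ$ is adjacent to one. The moves preserve this class of weighted trees. Move (I) adds or removes a free leaf at a non-leaf of $\Gamma^\circ$. Move (II) duplicates a leaf of $\Gamma^\circ$ together with its free leaf. No set with nonempty link is tied. So the balanced functions are those taking constant values $a$ and $b$ on the two sides of the bipartition, and $|\lambda|=a+b$.

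If $\Gamma^\circ\cong\Lambda^\circ$, the reduced graphs are related by moves (I).

Suppose that $\Gamma$ has diameter at least $5$. The non-leaves of $\Gamma^\circ$ then span a tree with at least one edge. Moves (I) and (II) preserve this tree, its masses, and the total mass of the leaves of $\Gamma^\circ$ at each of its vertices. If a sequence of moves ends with all masses $1$, the parameters $a$ and $b$ of its moves (III) must therefore each add up to zero. So $t=1$ and $\Gamma^\circ\cong\Lambda^\circ$.

If $\Gamma$ has diameter $3$ or $4$, then $\Gamma^\circ$ is a star with $n\ge1$ edges. The product of the total masses of its two sides is $n$. This product is preserved by (I) and (II), and is divided by the scale in (III). Any two such stars, with $n$ and $n'$ edges, are related by folding to one edge, rescaling and splitting. So the corresponding factors satisfy $\rL(A_\Gamma)^t\cong\rL(A_\Lambda)$ exactly when $t=n/n'$.
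\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corD}}]
A dominated vertex belongs to a two-pair. So $\Gamma^{\red}=\Gamma$, with all vertices abelian. Moves (I) and (II) and their inverses also require a two-pair, so only move (III) applies. If the masses return to $1$, the balanced functions used add up to zero. Hence $t=1$ and $\Lambda^{\red}\cong\Gamma$. Since $\Lambda^{\red}$ has no free vertex, it is obtained from $\Lambda$ only by identifying vertices with the same star. The converse follows from $\sA\ot\sA\cong\sA$.
\end{proof}

We close with an example in which all three moves are used.

\begin{remark}
Let $\Gamma_k$ be the disjoint union of $k$ cones over a pentagon. Then
\[
\rL(A_{\Gamma_2}\times A_{\Gamma_6})\cong\rL(A_{\Gamma_3}\times A_{\Gamma_4}).
\]
Indeed, in each join factor, move (I) adds a free vertex $x$, and the inverse of move (II) folds the $k$ cones into one cone whose apex $u$ has mass $k$. The function $1_u+1_x$ is balanced by Lemma \ref{elementary} (4). Opposite multiples of it in the two join factors change the masses $(2,6)$ into $(3,4)$ with scale $1$.
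\end{remark}

\end{document}
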